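\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\mm}{\mathbf{m}}

\begin{document}
\title{Sharp long-time asymptotics in every dimension for the nonlocal porous medium
equation with absorption or convection}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rates of convergence to the Barenblatt profile are obtained for the porous medium equation with
pressure $(-\Delta)^{-s}u$, with or without absorption or convection, in every dimension $N$ and for
all $0<s<\min(1,N/2)$. The rates hold in relative entropy, in the Wasserstein metric and in $L^1$.
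They are optimal in the diffusion dominated regimes, except possibly for a logarithmic factor at one
absorption exponent. Critical absorption is also treated. The main tool is a sharp entropy-entropy
dissipation inequality, in which the entropy belongs to a local porous medium equation and the
dissipation is computed along the nonlocal flow.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

A density $u(y,\tau)$ that is transported by Darcy's law satisfies $u_\tau=\nabla\cdot(u\nabla P)$,
and the model is closed by relating the pressure $P$ to $u$. A power law gives the classical porous
medium equation. Long range interactions lead instead to the Riesz potential
\[
P=(-\Delta)^{-s}u=K*u,\qquad K(y)=\frac{\Gamma(N/2-s)}{4^s\pi^{N/2}\Gamma(s)}|y|^{2s-N},
\qquad 0<s<\min(1,N/2),
\]
and to the equation of Caffarelli and V\'azquez~\cite{CV1},
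\begin{equation}\label{eq:free}
u_\tau-\nabla\cdot(u\nabla(-\Delta)^{-s}u)=0,\qquad y\in\R^N.
\end{equation}
Its regularity theory and gradient flow structure are developed in~\cite{CSV,LMS}. After rescaling,
solutions converge to a compactly supported Barenblatt profile~\cite{CV2}, which was computed
in~\cite{BIK}. We study the speed of this convergence for Eq.~\eqref{eq:free}, for the equation with
absorption
\begin{equation}\label{eq:abs}
u_\tau-\nabla\cdot(u\nabla(-\Delta)^{-s}u)=-u^r,
\end{equation}
and for the equation with convection in a fixed direction $\bb\in\R^N$,
\begin{equation}\label{eq:conv}
u_\tau-\nabla\cdot(u\nabla(-\Delta)^{-s}u)=-\bb\cdot\nabla u^q .
\end{equation}

In one dimension, Carrillo, Huang, Santos and V\'azquez~\cite{CHSV} found the sharp rate for
Eq.~\eqref{eq:free}. They derived an entropy-entropy dissipation inequality from the displacement
convexity of the Riesz energy, a property that is not available for $N\ge2$, and they left the rate
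in higher dimensions as an open problem. Building on that inequality, Feo, Huang and
Volzone~\cite{FHV} treated~\eqref{eq:abs} and~\eqref{eq:conv} for $N=1$ and $s<1/2$, when diffusion
dominates. In the notation of Section~\ref{sec:main}, their main theorems state that
\begin{equation}\label{eq:old}
H[\rho(t)|\rho_{M(t)}]\le C(1+t)^2e^{-2\min(1,\lambda\delta)t},\qquad
H[\rho(t)|\rho_{M}]\le C(1+t)^2e^{-2\min(1,\lambda\theta)t},
\end{equation}
respectively. They obtain a slower rate in $L^1$ under an additional hypothesis of uniform H\"older
continuity. In several dimensions, convergence to equilibrium in H\"older norms has recently been
proved for confined equations with anisotropic kernels~\cite{CGPS}. We know of no earlier rate for
general solutions of any of the three equations above when $N\ge2$.

In this paper, the bounds~\eqref{eq:old} are extended to all $N$ and all $0<s<\min(1,N/2)$, and the
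factor $(1+t)^2$ is removed except at resonance. The corresponding rates are proved in $L^1$ with no
regularity hypothesis, and lower bounds show that the exponents are optimal. In particular, we obtain
the sharp rate for Eq.~\eqref{eq:free} asked for in~\cite{CHSV}. The method also reaches the critical
absorption exponent. There the mass decays logarithmically, as it does for the local
equation~\cite{GV}.

The main idea is to change the entropy. The Barenblatt profile of Eq.~\eqref{eq:free} is also the
profile of a \emph{local} porous medium equation with exponent $(2-s)/(1-s)$. We differentiate the
entropy~\cite{CT1,Otto} of this local equation along the nonlocal flow. Entropies have been borrowed
in this way for fourth order equations~\cite{CT2,MMS}. In our setting the gain is that the required
inequality behaves well under symmetric rearrangement. For radial functions we prove it by means of
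the height function of Delgadino, Yan and Yao~\cite{DYY}.

Section~\ref{sec:main} collects the basic estimates and states the results. The entropy-entropy
dissipation inequality is proved in Section~\ref{sec:ineq}. It is applied to absorption in
Section~\ref{sec:abs} and to convection in Section~\ref{sec:conv}. Section~\ref{sec:end} lists what
remains open.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Basic estimates and main results}\label{sec:main}

Throughout, $N\ge1$, $0<s<\min(1,N/2)$, $r,q>1$, and
\[
\kappa=1-s,\qquad p=1/\kappa>1,\qquad \lambda=N+2\kappa .
\]
A function is called \emph{admissible} if it is non-negative, not identically zero, and belongs to
$L^1(\R^N,(1+|x|^2)\mathrm{d}x)\cap L^\infty(\R^N)$. The initial datum $u_0$ is always admissible.
As in~\cite{FHV}, solutions are defined through the regularised problem
\begin{equation}\label{eq:reg}
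u^\epsilon_\tau=\nabla\cdot(u^\epsilon\nabla K*u^\epsilon)-\alpha(u^\epsilon)^r
-\bb\cdot\nabla(u^\epsilon)^q+\epsilon\Delta u^\epsilon,\qquad u^\epsilon(0)=u_0 .
\end{equation}
Here $\alpha=1$, $\bb=0$ for Eq.~\eqref{eq:abs}, $\alpha=0$ for Eq.~\eqref{eq:conv}, and both vanish
for Eq.~\eqref{eq:free}. A \emph{weak solution} is a function $u$ such that
$u^{\epsilon}(\tau)\rightharpoonup u(\tau)$ weakly* for every $\tau$, along some sequence
$\epsilon\to0$. Uniqueness is not assumed.

In the similarity variables
\begin{equation}\label{eq:sim}
t=\tfrac1\lambda\log(1+\lambda\tau),\qquad x=e^{-t}y,\qquad \rho(x,t)=e^{Nt}u(y,\tau),
\end{equation}
the three equations take the form
\[
\rho_t=\nabla\cdot\big(\rho\nabla K*\rho+x\rho\big)-\alpha e^{-\lambda\delta t}\rho^r
-e^{-\lambda\theta t}\bb\cdot\nabla\rho^q,\qquad
\delta=\frac{N(r-1)}{\lambda}-1,\quad\theta=\frac{N(q-1)+1}{\lambda}-1 .
\]
Diffusion dominates when $\delta>0$, respectively $\theta>0$.

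We will need the operator $(-\Delta)^\kappa$ in two different dimensions. In $\R^d$ it is denoted by
\[
L_dv(x)=c_d\,\mathrm{p.v.}\!\int_{\R^d}\frac{v(x)-v(z)}{|x-z|^{d+2\kappa}}\dd z,\qquad
c_d=\frac{4^\kappa\kappa\,\Gamma(d/2+\kappa)}{\pi^{d/2}\Gamma(1-\kappa)},
\]
and the Dirichlet form of $L_N$ is
\[
\E(v_1,v_2)=\frac{c_N}2\iint\frac{(v_1(x)-v_1(z))(v_2(x)-v_2(z))}{|x-z|^{\lambda}}\dd x\dd z .
\]
Radial functions are identified with their profiles, so they can be read in any dimension. By a
formula of Getoor~\cite{Getoor} (see also~\cite{Dyda}),
$L_d(R^2-|x|^2)_+^\kappa=4^\kappa\Gamma(1+\kappa)\Gamma(d/2+\kappa)/\Gamma(d/2)$ for $|x|<R$.
The Barenblatt profile of mass $M$ is
\[
\rho_M(x)=k\,(R^2-|x|^2)_+^\kappa,\qquad
k=\frac{N\,\Gamma(N/2)}{4^\kappa\Gamma(1+\kappa)\Gamma(N/2+\kappa)},
\]
where $R$ is the multiple of $M^{1/\lambda}$ for which $\int\rho_M=M$. Therefore
\begin{equation}\label{eq:getoor}
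L_N\rho_M=N\quad\text{and}\quad L_{N+2}\,\rho_M=\lambda\qquad\text{for }|x|<R .
\end{equation}
Moreover~\cite{CV2,BIK}, there is a constant $C_M$ such that
\begin{equation}\label{eq:obstacle}
K*\rho_M+\tfrac12|x|^2\ge C_M\quad\text{in }\R^N,\qquad\text{with equality for }|x|\le R .
\end{equation}

Next we introduce a local pressure and its primitive,
\[
\Pi(\ell)=\tfrac12(\ell/k)^p,\qquad \Phi(\ell)=\frac{\ell\,\Pi(\ell)}{p+1},
\qquad\text{so that}\qquad \Pi(\rho_M)=\tfrac12(R^2-|x|^2)_+ ,
\]
together with the functionals
\[
E[\rho]=\frac12\int\rho\,K*\rho,\qquad V[\rho]=\frac12\int|x|^2\rho,\qquad
S[\rho]=\int\Phi(\rho),\qquad D[\rho]=p\,\E(\Phi(\rho),\rho)\in[0,\infty].
\]
The entropy used in~\cite{CHSV,FHV} is $H=E+V$, whereas ours is
\[
G=S+V .
\]
For each of these functionals we write $G[\rho|\rho_M]=G[\rho]-G[\rho_M]$, and so on. Symmetrisation
gives $-\int\rho_M\,x\cdot\nabla K*\rho_M=(N-2s)E[\rho_M]$. Together with~\eqref{eq:obstacle} and the
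formula for $\Pi(\rho_M)$, this yields
\begin{equation}\label{eq:profile}
(N-2s)E[\rho_M]=2V[\rho_M],\qquad \frac{\mathrm d}{\mathrm dM}G[\rho_M]=\frac{R^2}2 .
\end{equation}
Both $S[\rho_M]$ and $V[\rho_M]$ are constant multiples of $M^{1+2/\lambda}$.

The following proposition contains all that we use about weak solutions.

\begin{prop}[Basic estimates]\label{prop:basic}
Weak solutions exist for all time. For any of them, $t\mapsto\rho(t)$ is weakly continuous in $L^1$,
each $\rho(t)$ is admissible, and with $M(t)=\int\rho(t)$ we have
\begin{equation}\label{eq:sup}
\|\rho(t)\|_\infty\le e^{Nt}\|u_0\|_\infty\quad(t\ge0),\qquad
\|\rho(t)\|_\infty\le C(N,s)M(t-1)^{2\kappa/\lambda}\quad(t\ge1).
\end{equation}
The functions $M$, $\mm=\int x\rho$ and $V[\rho]$ are locally Lipschitz in $t$, and
\begin{align}
M'&=-\alpha e^{-\lambda\delta t}\int\rho^r,\label{eq:dM}\\
\mm'&=-\mm-\alpha e^{-\lambda\delta t}\int x\rho^r+e^{-\lambda\theta t}\,\bb\int\rho^q,\label{eq:dm}\\
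V[\rho]'&=(N-2s)E[\rho]-2V[\rho]-\alpha e^{-\lambda\delta t}\int\frac{|x|^2}2\rho^r
+e^{-\lambda\theta t}\,\bb\cdot\!\int x\rho^q,\label{eq:dV}\\
S[\rho]'&\le-D[\rho]+Np\,S[\rho]-\alpha e^{-\lambda\delta t}\int\Pi(\rho)\rho^r.\label{eq:dS}
\end{align}
Here and below, $f'\le g$ means that $-\int_0^\infty f\zeta'\le f(0)\zeta(0)+\int_0^\infty g\zeta$
for all non-negative Lipschitz functions $\zeta$ with compact support in $[0,\infty)$.
\end{prop}

\begin{proof}
We write $v=u^\epsilon$ with $0<\epsilon\le1$, and extend the powers in~\eqref{eq:reg} as odd
functions.

\emph{The regularised problem.} Since $\nabla K$ is odd and $\kappa>1-2s$, we have
$\|\nabla K*v\|_\infty\le C(\|v\|_1+[v]_\kappa)$, where $[\,\cdot\,]_\kappa$ is the H\"older seminorm.
Hence, for small $T$, Duhamel's formula defines a contraction on a ball for the norm
$\sup_{0<\tau<T}(\|v\|_1+\|v\|_\infty+\tau^{\kappa/2}[v]_\kappa)$. The map $v\mapsto\nabla K*v$ loses
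at most $\kappa<1$ derivatives in the H\"older scale. Iterating the heat kernel estimates therefore
shows that the solution is classical for $\tau>0$, with bounded second derivatives locally in time.
It is continuous in $L^1$ up to $\tau=0$. By Kato's inequality $\int v_-$ and $\int v_+$ do not
increase, so $v\ge0$ and the mass does not increase.

At a maximum point $y_0$ of $v(\tau)$ the equation gives $v_\tau\le-vL_Nv$. As in~\cite{CC}, we keep
only the region $|z-y_0|>\ell$ in the singular integral, which gives
$L_Nv(y_0)\ge c\|v\|_\infty\ell^{-2\kappa}-C\|v\|_1\ell^{-\lambda}$. Optimising in $\ell$, we find
$\frac{\mathrm d}{\mathrm d\tau}\|v\|_\infty\le-c\|v\|_1^{-2\kappa/N}\|v\|_\infty^{1+\lambda/N}$.
Thus
\begin{equation}\label{eq:smoothing}
\|v(\tau)\|_\infty\le\|u_0\|_\infty,\qquad
\|v(\tau)\|_\infty\le C(N,s)\|v(\tau_0)\|_1^{2\kappa/\lambda}(\tau-\tau_0)^{-N/\lambda}
\quad(\tau>\tau_0\ge0).
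\end{equation}
With $\|v\|_1$ and $\|v\|_\infty$ bounded, Duhamel's formula gives a linear Gronwall inequality with
an integrable singularity for $[v]_\kappa$. So the solution is global.

\emph{Uniform bounds.} For $\varphi\in C_c^\infty(\R^N)$,
\begin{equation}\label{eq:weak}
\frac{\mathrm d}{\mathrm d\tau}\int\varphi v
=-\frac12\iint\nabla K(y-z)\cdot\big(\nabla\varphi(y)-\nabla\varphi(z)\big)v(y)v(z)
+\int\big(\epsilon v\Delta\varphi-\alpha v^r\varphi+v^q\,\bb\cdot\nabla\varphi\big).
\end{equation}
The first integrand is at most $C\|D^2\varphi\|_\infty K(y-z)v(y)v(z)$ in absolute value. Take for
$\varphi$ non-negative cut-offs of $|y|^2$ with uniformly bounded Hessians. They satisfy
$|\nabla\varphi|^2\le C\varphi$, so Gronwall's inequality bounds $V[v]$ on bounded time intervals,
uniformly in $\epsilon$. Next, since $\Phi$ is convex and $v\Pi(v)-\Phi(v)=p\Phi(v)$,
\[
\partial_\tau\Phi(v)\le\nabla\cdot\big(\Phi(v)\nabla K*v-C\bb v^{p+q}\big)+\epsilon\Delta\Phi(v)
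-p\,\Phi(v)L_Nv-\alpha\Pi(v)v^r .
\]
Integration against cut-offs of $1$ gives
\begin{equation}\label{eq:Sv}
\frac{\mathrm d}{\mathrm d\tau}S[v]\le-D[v]-\alpha\int\Pi(v)v^r .
\end{equation}

\emph{The limit.} We have $(a^{p+1}-b^{p+1})(a-b)\ge|a-b|^{p+2}$ for $a,b\ge0$. So~\eqref{eq:Sv}
bounds $u^\epsilon$ in $L^{p+2}(0,T;W^{2\kappa/(p+2),p+2})$, while~\eqref{eq:weak} bounds
$u^\epsilon_\tau$ in a negative Sobolev space. By the Aubin--Lions lemma and the moment bound, every
sequence $\epsilon\to0$ has a subsequence converging in $L^1((0,T)\times\R^N)$ for all $T$. By the
equicontinuity in~\eqref{eq:weak}, it also converges weakly in $L^1$ at every time, and the limit is
weakly continuous. We can now pass to the limit in~\eqref{eq:smoothing}, in~\eqref{eq:weak} and, by
Fatou's lemma, in~\eqref{eq:Sv}. Dominated convergence then allows $\varphi=1,y_i,|y|^2$
in~\eqref{eq:weak}. The mass stays positive because its logarithmic derivative in $\tau$ is at least
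$-\|u_0\|_\infty^{r-1}$. The change of variables~\eqref{eq:sim} finishes the proof.
\end{proof}

Convergence will be measured by the three distances
\begin{equation}\label{eq:dist}
\|\rho-\rho_M\|_1,\qquad W_2(\rho,\rho_M),\qquad\|(-\Delta)^{-s/2}(\rho-\rho_M)\|_2,
\end{equation}
where $W_2$ is the Wasserstein metric on measures of mass $M$. The symbol $d(\rho,\rho_M)$ stands for
\emph{any one} of them. They are controlled by the entropies through standard inequalities of
Talagrand and Csisz\'ar--Kullback type~\cite{CT1,Otto,CHSV}. We include a proof in order to track the
dependence on $M$.

\begin{lem}\label{lem:dist}
If $\rho$ is admissible with mass $M$, then
$\|(-\Delta)^{-s/2}(\rho-\rho_M)\|_2^2\le2H[\rho|\rho_M]$ and
\[
W_2(\rho,\rho_M)^2\le2G[\rho|\rho_M],\qquad\int(|x|^2-R^2)_+\,\rho\le2G[\rho|\rho_M],\qquad
\|\rho-\rho_M\|_1^2\le C(N,s)\frac{M}{R^2}G[\rho|\rho_M].
\]
\end{lem}

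\begin{proof}
The first bound follows by expanding $H$ around $\rho_M$ and using~\eqref{eq:obstacle}. For the
others, write
\[
g:=G[\rho|\rho_M]=\int_{\R^N}\int_{\rho_M(x)}^{\rho(x)}\Big(\Pi(\ell)+\frac{|x|^2-R^2}2\Big)\dd\ell\dd x .
\]
The inner integral is non-negative, and it is at least $\frac12(|x|^2-R^2)\rho(x)$ when $|x|>R$. This
proves the moment bound and shows that $\rho_M$ minimises $G$. Along Wasserstein geodesics $S$ is
convex~\cite{McCann} and $V$ is $1$-convex, which gives the bound on $W_2$.

Finally, let $0<h\le1$ and let $\rho_{M_1}$ be the profile with squared radius $(1+h)R^2$. For
$\ell>\rho_{M_1}(x)$ the integrand above is at least $hR^2/2$. Hence
\[
\tfrac12\|\rho-\rho_M\|_1\le M_1-M+\int(\rho-\rho_{M_1})_+\le CMh+\frac{2g}{hR^2}.
\]
If $0<g\le MR^2$, choose $h^2=g/(MR^2)$. If $g=0$, let $h\to0$. If $g>MR^2$, use
$\|\rho-\rho_M\|_1\le2M$.
\end{proof}

By~\eqref{eq:dV} and~\eqref{eq:dS}, the dissipation of $G$ along Eq.~\eqref{eq:free} is at least
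\[
J[\rho]=D[\rho]-Np\,S[\rho]-(N-2s)E[\rho]+2V[\rho].
\]
For smooth compactly supported $\rho$ this equals
$\int\rho\,(\nabla K*\rho+x)\cdot(\nabla\Pi(\rho)+x)$, so even its sign is not evident. All our
results rest on the following theorem.

\begin{thm}[Entropy-entropy dissipation inequality]\label{thm:ineq}
Let $\rho$ be admissible with mass $M$. Then
\begin{gather}
D[\rho]\ge Np\,S[\rho]+\lambda S[\rho|\rho_M],\label{eq:GN}\\
Q[\rho]:=S[\rho|\rho_M]-E[\rho|\rho_M]\ge0.\label{eq:HLS}
\end{gather}
Consequently $H[\rho|\rho_M]\le G[\rho|\rho_M]$, and
\begin{equation}\label{eq:EED}
J[\rho]\ge2G[\rho|\rho_M]+(N-2s)Q[\rho].
\end{equation}
Equality holds throughout for the translates of $\rho_M$.
\end{thm}

We now state the convergence results. In each of them $u$ is any weak solution with admissible datum,
and $\rho$ is given by~\eqref{eq:sim}. The positive constants $c$ and $C$ may depend on the parameters
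and on the solution, but not on time. We say that a bound holds \emph{generically} if it holds for the
translated solutions $u(\cdot-y_0,\tau)$ for all $y_0\in\R^N$ with at most one exception.

\begin{thm}[Asymptotic convergence without lower order terms]\label{thm:free}
For Eq.~\eqref{eq:free},
\[
H[\rho(t)|\rho_M]\le G[\rho(t)|\rho_M]\le e^{-2t}G[u_0|\rho_M],\qquad d(\rho(t),\rho_M)\le Ce^{-t}.
\]
Generically, $d(\rho(t),\rho_M)\ge ce^{-t}$ for large $t$.
\end{thm}

\begin{thm}[Asymptotic convergence with absorption]\label{thm:abs}
Consider Eq.~\eqref{eq:abs} with $r>(2N+2-2s)/N$, that is $\delta>0$. Then $M(t)$ decreases to a
limit $M_\infty>0$, and
\[
H[\rho(t)|\rho_{M(t)}]\le G[\rho(t)|\rho_{M(t)}]\le C\omega(t)^2,\quad
d(\rho(t),\rho_{M(t)})\le C\omega(t),\quad
\omega(t)=\begin{cases}e^{-\min(1,\lambda\delta)t},&\lambda\delta\ne1,\\
(1+t)^{1/2}e^{-t},&\lambda\delta=1.\end{cases}
\]
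The lower bound $d(\rho(t),\rho_{M(t)})\ge ce^{-\min(1,\lambda\delta)t}$ for large $t$ holds for
every solution if $\lambda\delta\le1$, and generically if $\lambda\delta>1$.
\end{thm}

\begin{thm}[Asymptotic convergence with convection]\label{thm:conv}
Consider Eq.~\eqref{eq:conv} with $\bb\ne0$ and $q>(2N+1-2s)/N$, that is $\theta>0$. Then
\[
H[\rho(t)|\rho_M]\le G[\rho(t)|\rho_M]\le C\omega(t)^2,\quad d(\rho(t),\rho_M)\le C\omega(t),\quad
\omega(t)=\begin{cases}e^{-\min(1,\lambda\theta)t},&\lambda\theta\ne1,\\
(1+t)e^{-t},&\lambda\theta=1.\end{cases}
\]
The lower bound $d(\rho(t),\rho_M)\ge c\,\omega(t)$ for large $t$ holds for every solution if
$\lambda\theta\le1$, and generically if $\lambda\theta>1$.
\end{thm}

To return to the original variables, let
$u_M(y,\tau)=(1+\lambda\tau)^{-N/\lambda}\rho_M\big(y(1+\lambda\tau)^{-1/\lambda}\big)$, where $M$ is
the mass of $u(\tau)$. For $\lambda\delta\neq1$, Theorem~\ref{thm:abs} gives
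\[
\|u(\tau)-u_M(\tau)\|_1\le C(1+\lambda\tau)^{-\min(\frac1\lambda,\delta)},\qquad
\|(-\Delta)^{-s/2}(u-u_M)(\tau)\|_2\le C(1+\lambda\tau)^{-\frac{N-2s}{2\lambda}-\min(\frac1\lambda,\delta)} .
\]
Theorem~\ref{thm:conv} gives the same bounds with $\theta$ in place of $\delta$. Our last result
concerns the endpoint $\delta=0$.

\begin{thm}[Critical absorption]\label{thm:crit}
Consider Eq.~\eqref{eq:abs} with $r=(2N+2-2s)/N$. Let $\gamma=2(1-s)/N$ and $c_*=\int\rho_1^r$, where
$\rho_1$ is the profile of mass one. Then, as $t=\frac1\lambda\log(1+\lambda\tau)\to\infty$,
\[
M(t)=(\gamma c_*t)^{-1/\gamma}\Big(1+O\Big(\frac{\log t}t\Big)\Big),\qquad
\frac{\|\rho(t)-\rho_{M(t)}\|_1}{M(t)}=O\Big(\frac1t\Big).
\]
\end{thm}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The entropy-entropy dissipation inequality}\label{sec:ineq}

In this section we prove Theorem~\ref{thm:ineq}, together with the following estimate. It will allow
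the remainder $Q$ in~\eqref{eq:EED} to absorb the absorption term.

\begin{prop}\label{prop:force}
If $\rho$ is admissible with mass $M$, then
\[
\int\rho^r\Big(\Pi(\rho)+\frac{|x|^2-R^2}2\Big)\ge
-C(s,r)\,\rho_M(0)^{r-1}\big(S[\rho_M]\,Q[\rho]\big)^{1/2}.
\]
\end{prop}

We first cut $\rho$ into horizontal layers and match them with the layers of $\rho_M$. The
interaction of two layers in $D$ turns out to be convex in the reciprocals of their volumes. Its
linearisation at $\rho_M$ is the operator $L_{N+2}$, and a Picone inequality for this operator
gives~\eqref{eq:GN}.

\subsection{Rearrangement and decomposition into layers}

It suffices to prove~\eqref{eq:GN}, \eqref{eq:HLS} and Proposition~\ref{prop:force} when
\begin{equation}\label{eq:class}
\rho\text{ is radial and non-increasing, and }|\{\rho=\|\rho\|_\infty\}|>0 .
\end{equation}
Indeed, symmetric decreasing rearrangement preserves the integrals of powers of $\rho$, does not
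increase $\int|x|^2\rho^r$, and does not decrease $E$ by the Riesz inequality~\cite[Chapter 3]{LL}.
It does not increase $D$ either, by a classical argument (compare~\cite{AL}). Namely,
\begin{equation}\label{eq:levels}
D[\rho]=p\int_0^\infty\!\!\int_0^\infty\Pi(\ell)\,\E(\one_{\{\rho>\ell\}},\one_{\{\rho>\ell'\}})\dd\ell\dd\ell',
\qquad
\E(\one_A,\one_{A'})=c_N\int_A\int_{\R^N\setminus A'}\frac{\mathrm dz\dd x}{|x-z|^\lambda}
\quad\text{for }A\subset A'.
\end{equation}
Replace the kernel by the integrable function $k_j=\min(j,|\cdot|^{-\lambda})$. The last double
integral becomes $|A|\,\|k_j\|_1-\int_A\int_{A'}k_j(x-z)$, which does not increase under
rearrangement, again by the Riesz inequality. Then let $j\to\infty$.

To obtain a flat top, replace $\rho$ by $\min(\rho,\ell)$ and let $\ell\uparrow\|\rho\|_\infty$.
By~\eqref{eq:levels} this truncation does not increase $D$. All the other quantities, including the
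mass, converge.

Assume~\eqref{eq:class} from now on. Let $B_\xi\subset\R^N$ be the centred ball of radius $\xi$. For
$w>0$, let $\chi_w$ be the probability density that equals $w$ on the centred ball of volume $1/w$.
On the interval $(0,R)$ we define the measures
\begin{equation}\label{eq:munu}
\mathrm d\mu=|B_\xi|\,|\rho_M'(\xi)|\dd\xi,\qquad
\mathrm d\nu=\Pi(\rho_M)\dd\mu=\kappa|B_1|\,\rho_M(\xi)\,\xi^{N+1}\dd\xi .
\end{equation}
Their total masses are $M$ and $S[\rho_M]$. Define $\phi(\xi)\in(0,\|\rho\|_\infty)$ by
\[
\int\min\big(\rho(x),\phi(\xi)\big)\dd x=\mu\big((\xi,R)\big),\qquad0<\xi<R,
\]
and put $\phi=0$ on $[R,\infty)$. This is the height function of~\cite{DYY}, parametrised so that
$\phi=\rho_M$ when $\rho=\rho_M$. The map $\ell\mapsto\int\min(\rho,\ell)$ has slope
$|\{\rho>\ell\}|$, which is bounded below on $(0,\|\rho\|_\infty)$ by~\eqref{eq:class}. Hence $\phi$
is absolutely continuous. On $(0,R)$ set
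\[
w(\xi)=\frac1{|\{\rho>\phi(\xi)\}|},\qquad\bar w(\xi)=\frac1{|B_\xi|},\qquad
Z=\frac w{\bar w},\qquad Y=\frac\phi{\rho_M}.
\]
Then $\phi'=Z\rho_M'$ almost everywhere, that is, $-\phi'\dd\xi=w\dd\mu$. The function $w$ is
positive, bounded and non-increasing. So $Z$ is bounded and of bounded variation, and
$0\le Y\le\|Z\|_\infty$.

Let $\Psi\in C^1([0,\infty))$ with $\Psi(0)=0$. The layer cake formula becomes
\begin{equation}\label{eq:cake}
\Psi(\rho)=\int\Psi'(\phi(\xi))\,\chi_{w(\xi)}\dd\mu(\xi),\qquad\text{and in particular}\qquad
S[\rho]=\int Y^p\dd\nu .
\end{equation}
Since $Z\dd\mu=-|B_\xi|\phi'\dd\xi$, an integration by parts gives
\begin{equation}\label{eq:parts}
\frac1{N+2}\int\Psi'(\phi)\,\xi^2Z\dd\mu=|B_1|\int_0^R\Psi(\phi)\,\xi^{N+1}\dd\xi
=p\int\frac{\Psi(\phi)}{\rho_M}\dd\nu .
\end{equation}

\subsection{The interaction of two layers}

Define the symmetric functions
\[
f(w_1,w_2)=\E(\chi_{w_1},\chi_{w_2}),\qquad e(w_1,w_2)=\int\chi_{w_1}\,K*\chi_{w_2}.
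\]
They are homogeneous of degrees $\lambda/N$ and $\beta=(N-2s)/N\in(0,1)$ respectively, and $f$ may be
infinite on the diagonal. Subscripts on $f$ and $e$ denote partial derivatives. By~\eqref{eq:cake}
and Tonelli's theorem,
\begin{equation}\label{eq:DE}
D[\rho]=p\iint Y(\xi)^pf(w(\xi),w(\eta))\dd\mu(\eta)\dd\nu(\xi),\qquad
E[\rho]=\frac12\iint e(w(\xi),w(\eta))\dd\mu(\eta)\dd\mu(\xi).
\end{equation}
We write $\one_\eta$ for the indicator of the centred ball of radius $\eta$, in any dimension. The
shift from $N$ to $N+2$ in the next lemma is a form of Bochner's relation. It also appears
in~\cite{Dyda} and, in connection with symmetrisation, in~\cite{FV}. Part (c) is a case of the
convexity discovered in~\cite{DYY}.

\begin{lem}\label{lem:two}
The functions $f$ and $e$ are smooth off the diagonal, and:
\begin{itemize}
\item[(a)] $f$ is convex on $\{0<w_1\le w_2\}$;
\item[(b)] $f_2(|B_\xi|^{-1},|B_\eta|^{-1})=(L_{N+2}\one_\eta)(\xi)$ for $\xi\ne\eta$;
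\item[(c)] $e$ is non-decreasing in each variable, and concave on $\{0<w_1\le w_2\}$.
\end{itemize}
\end{lem}

\begin{proof}
Let $F(a,b;c;\zeta)=\sum_j\frac{(a)_j(b)_j}{(c)_j\,j!}\zeta^j$ be the hypergeometric series. For
$|x|<|z|$ in $\R^d$, the mean of $|x-z|^{-d-2\kappa}$ over the direction of either point is
$|z|^{-d-2\kappa}F(\frac d2+\kappa,1+\kappa;\frac d2;|x|^2/|z|^2)$. Integrating this classical formula
term by term, we get
\begin{equation}\label{eq:ball}
(L_d\one_\eta)(\xi)=
\begin{cases}
A_d\,\eta^{-2\kappa}F\big(\frac d2+\kappa,\kappa;\frac d2;\xi^2/\eta^2\big),&\xi<\eta,\\[3pt]
-\frac{2\kappa}dA_d\,\eta^d\xi^{-d-2\kappa}F\big(\frac d2+\kappa,1+\kappa;\frac d2+1;\eta^2/\xi^2\big),&\xi>\eta,
\end{cases}
\end{equation}
where $A_d=\frac{4^\kappa\Gamma(d/2+\kappa)}{\Gamma(d/2)\Gamma(1-\kappa)}$. Note that
$A_{N+2}=\frac\lambda NA_N$. Averaging the first line over $B_\xi$, with $d=N$, gives
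\begin{equation}\label{eq:series}
f(|B_\xi|^{-1},|B_\eta|^{-1})=\frac{A_N}{|B_1|}\sum_{j\ge0}a_j\,\xi^{2j}\eta^{-\lambda-2j}
\quad(\xi\le\eta),\qquad a_j=\frac{(\lambda/2)_j(\kappa)_j}{(N/2+1)_j\,j!}>0 .
\end{equation}

(a) For $w_1\le w_2$, formula~\eqref{eq:series} writes $f$ as a sum of positive multiples of
$w_1^aw_2^{-b}$, with $b=2j/N$ and $a=b+\lambda/N$. The Hessian of such a term has non-negative
diagonal entries. Its determinant has the sign of $ab(a-b-1)\ge0$. So each term is convex.

(b) The derivative with respect to $|B_\eta|^{-1}$ is $-\frac{|B_1|}N\eta^{N+1}\partial_\eta$. Hence
$f_2$ equals
\[
\frac{A_N}N\sum_{j\ge0}(\lambda+2j)a_j\,\xi^{2j}\eta^{-2\kappa-2j}\quad(\xi<\eta),\qquad
-\frac{A_N}N\sum_{j\ge0}2(j+1)a_{j+1}\,\eta^{N+2+2j}\xi^{-\lambda-2-2j}\quad(\xi>\eta).
\]
These are the two lines of~\eqref{eq:ball} with $d=N+2$, because
\[
(\lambda+2j)a_j=\lambda\frac{(\lambda/2+1)_j(\kappa)_j}{(N/2+1)_j\,j!},\qquad
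2(j+1)a_{j+1}=\frac{2\kappa\lambda}{N+2}\,\frac{(\lambda/2+1)_j(1+\kappa)_j}{(N/2+2)_j\,j!}.
\]

(c) The function $K*\chi_{w_2}$ is radially decreasing, and $e$ is its mean over the ball of volume
$1/w_1$. So $e$ is non-decreasing in $w_1$, and by symmetry in $w_2$. By~\eqref{eq:ball},
$-\Delta(K*\one_\eta)=L_N\one_\eta$ is a power series in $|x|^2$ with positive coefficients inside
$B_\eta$. The radial function $K*\one_\eta$ is therefore a constant minus such a series there.
Averaging and using homogeneity, we find
\[
e(w_1,w_2)=b_0w_1^\beta-\sum_{j\ge1}b_j\,w_1^{\beta+2j/N}w_2^{-2j/N}\quad(w_1<w_2),\qquad b_j>0 .
\]
Thus $e_{12}\ge0$. By Euler's relation for $e_1$ and $e_2$, the Hessian of $e$ evaluated on the vector
$(w_1h_1,w_2h_2)$ is
\[
-w_1w_2e_{12}(h_1-h_2)^2-(1-\beta)\big(w_1e_1h_1^2+w_2e_2h_2^2\big)\le0 .
\]
Concavity extends to the diagonal because $e$ is continuous.
\end{proof}

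Both $w$ and $\bar w$ are non-increasing. So for $\xi\neq\eta$ the points $(w(\xi),w(\eta))$ and
$(\bar w(\xi),\bar w(\eta))$ lie in the same closed half of the quadrant, and the second one lies in
its interior. We may therefore compare $f$ and $e$ at the first point with their tangent planes at the
second. A bar over $f$, $e$ or their derivatives denotes evaluation at $(\bar w(\xi),\bar w(\eta))$.

\subsection{The lower bound for the dissipation}

\begin{lem}\label{lem:point}
For almost every $\xi\in(0,R)$, the principal value $L_{N+2}\phi(\xi)$ exists and
\[
\int f(w(\xi),w(\eta))\dd\mu(\eta)\ge L_{N+2}\phi(\xi)-2\kappa .
\]
\end{lem}

\begin{proof}
Fix a point $\xi$ at which $Z$ is differentiable. Then $|Z(\eta)-Z(\xi)|\le C_\xi|\eta-\xi|$ on
$(0,R)$. Lemma~\ref{lem:two}(a) and Euler's relation
$\bar w(\xi)\bar f_1+\bar w(\eta)\bar f_2=\frac\lambda N\bar f$ give
\begin{equation}\label{eq:tangent}
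f(w(\xi),w(\eta))\ge\Big(1+\frac\lambda N\big(Z(\xi)-1\big)\Big)\bar f
+\big(Z(\eta)-Z(\xi)\big)\bar w(\eta)\bar f_2 .
\end{equation}
The profile $\rho_M$ is smooth near the closure of $B_\xi$, so~\eqref{eq:getoor} gives
$\int\bar f\dd\mu(\eta)=\E(\chi_{\bar w(\xi)},\rho_M)=N$. The first term on the right
of~\eqref{eq:tangent} thus has integral $\lambda Z(\xi)-2\kappa$.

By Lemma~\ref{lem:two}(b), the integral of the second term is
\begin{equation}\label{eq:second}
\int_0^R\big(Z(\eta)-Z(\xi)\big)\,(L_{N+2}\one_\eta)(\xi)\,|\rho_M'(\eta)|\dd\eta .
\end{equation}
It converges absolutely, since $|L_{N+2}\one_\eta(\xi)|\le C|\xi-\eta|^{-2\kappa}$ and $\kappa<1$. On
the other hand,
\[
\phi-Z(\xi)\rho_M=\int_0^R\big(Z(\eta)-Z(\xi)\big)\,\one_\eta\,|\rho_M'(\eta)|\dd\eta .
\]
For each $\eta$, the integrand defining $L_{N+2}\one_\eta(\xi)$ has constant sign. By Fubini's theorem,
the integral defining $L_{N+2}(\phi-Z(\xi)\rho_M)(\xi)$ therefore converges absolutely and
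equals~\eqref{eq:second}. By~\eqref{eq:getoor}, its value is $L_{N+2}\phi(\xi)-\lambda Z(\xi)$. The
two terms containing $Z(\xi)$ cancel.
\end{proof}

The next lemma is a Picone inequality, in the spirit of the ground state representations
of~\cite{FS}.

\begin{lem}\label{lem:picone}
We have $\int Y^p\,L_{N+2}\phi\dd\nu\ge\lambda\int Y^{p+1}\dd\nu$.
\end{lem}

\begin{proof}
We work in $\R^{N+2}$ and set $Y=0$ for $|x|\ge R$. By~\eqref{eq:munu}, $\nu$ corresponds to a
constant multiple of $\rho_M\dd x$. Let $L^\epsilon$ be the operator $L_{N+2}$ with its integral
restricted to $|x-z|>\epsilon$. Since $\phi=Y\rho_M$, symmetrisation gives
\[
\int\rho_MY^p\big(L^\epsilon\phi-YL^\epsilon\rho_M\big)
=\frac{c_{N+2}}2\iint_{|x-z|>\epsilon}\rho_M(x)\rho_M(z)
\frac{(Y(x)^p-Y(z)^p)(Y(x)-Y(z))}{|x-z|^{\lambda+2}}\ge0 .
\]
As $Y$ is bounded, the lemma follows from~\eqref{eq:getoor} once we know that $L^\epsilon\phi$ and
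$L^\epsilon\rho_M$ converge in $L^1$ as $\epsilon\to0$.

Let $h\in\R^{N+2}$ with $|h|<R/2$, and split $\nabla\phi=Z\nabla\rho_M$ at the radius $R-|h|$. The
outer part has $L^1$ norm $O(|h|^\kappa)$. The inner part has total variation $O(|h|^{\kappa-1})$,
because $Z$ is bounded and of bounded variation. So
$\|\nabla\phi(\cdot+h)-\nabla\phi\|_1\le C|h|^\kappa$, and consequently, for all $h$,
\[
\|2\phi-\phi(\cdot+h)-\phi(\cdot-h)\|_1\le C\min(1,|h|^{1+\kappa}).
\]
Since $1+\kappa>2\kappa$, this is integrable against $|h|^{-N-2-2\kappa}$, which proves the
convergence of $L^\epsilon\phi$. The profile $\rho_M$ is the case $Z=1$.
\end{proof}

\begin{proof}[Proof of~\eqref{eq:GN}]
By~\eqref{eq:DE} and the last two lemmas, $D[\rho]\ge p\int(\lambda Y^{p+1}-2\kappa Y^p)\dd\nu$.
Using~\eqref{eq:cake} and $\lambda=N+2\kappa$, we get
\[
D[\rho]-Np\,S[\rho]\ge\lambda\int pY^p(Y-1)\dd\nu\ge\lambda\int(Y^p-1)\dd\nu=\lambda S[\rho|\rho_M].
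\]
The second inequality holds because $pY^p(Y-1)\ge pY^{p-1}(Y-1)\ge Y^p-1$.
\end{proof}

\subsection{Comparison of the two entropies}

Inequality~\eqref{eq:HLS} says that $\rho_M$ minimises the aggregation-diffusion energy $S-E$ at fixed
mass. This is essentially known from the uniqueness theorems of~\cite{DYY,CCH}. We need it with the
remainder
\begin{equation}\label{eq:rem}
Q[\rho]\ge\int\big(Y^p-1-p(Y-1)\big)\dd\nu\ge c(p)\int(1-Y)_+^2\dd\nu .
\end{equation}

\begin{proof}[Proof of~\eqref{eq:rem} and of Theorem~\ref{thm:ineq}]
By~\eqref{eq:DE}, Lemma~\ref{lem:two}(c) and symmetry,
\[
E[\rho|\rho_M]\le\int\big(Z(\xi)-1\big)\Big(\int\bar w(\xi)\bar e_1\dd\mu(\eta)\Big)\dd\mu(\xi).
\]
The integrals converge absolutely, because $0\le w_1e_1\le\beta e\le Cw_1^\beta$.
By~\eqref{eq:obstacle},
\[
\int\bar e\dd\mu(\eta)=\frac1{|B_\xi|}\int_{B_\xi}K*\rho_M=C_M-\frac{N\xi^2}{2(N+2)} .
\]
The same bound on $e_1$ lets us apply $-\frac\xi N\partial_\xi$ under the integral sign, which gives
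$\int\bar w(\xi)\bar e_1\dd\mu(\eta)=\xi^2/(N+2)$. Now use~\eqref{eq:parts} with $\Psi(\ell)=\ell$,
once for $\rho$ and once for $\rho_M$:
\[
E[\rho|\rho_M]\le\frac1{N+2}\int\xi^2(Z-1)\dd\mu=p\int(Y-1)\dd\nu .
\]
Together with~\eqref{eq:cake}, this is the first inequality in~\eqref{eq:rem}. The second is
elementary, since $p>1$. This proves~\eqref{eq:HLS}.

Now let $\rho$ be any admissible function. We have $G[\rho|\rho_M]-H[\rho|\rho_M]=Q[\rho]\ge0$.
By~\eqref{eq:GN}, \eqref{eq:profile} and $\lambda=2+(N-2s)$,
\[
J[\rho]\ge\lambda S[\rho|\rho_M]-(N-2s)E[\rho|\rho_M]+2V[\rho|\rho_M]
=2G[\rho|\rho_M]+(N-2s)Q[\rho].
\]
Finally, $D[\rho_M]=Np\,S[\rho_M]$ by~\eqref{eq:DE} and $\int\bar f\dd\mu=N$. Since $D$, $S$ and $E$
are translation invariant, equality holds for the translates of $\rho_M$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:force}]
We again assume~\eqref{eq:class}. By the convexity of $Z\mapsto Z^{-2/N}$,
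\[
\int\frac{|x|^2}2\chi_{w(\xi)}\dd x=\frac{N\xi^2}{2(N+2)}Z^{-2/N}\ge\frac{\xi^2}2-\frac{\xi^2Z}{N+2}.
\]
Hence~\eqref{eq:cake} and~\eqref{eq:parts} give
\begin{align*}
\int\frac{|x|^2}2\rho^r&\ge\int r\phi^{r-1}\frac{\xi^2}2\dd\mu-p\int\phi^{r-1}Y\dd\nu,\\
\int\rho^r\Big(\Pi(\rho)-\frac{R^2}2\Big)&=(r+p)\int\phi^{r-1}Y^p\dd\nu-\int r\phi^{r-1}\frac{R^2}2\dd\mu .
\end{align*}
Since $\frac12(R^2-\xi^2)\dd\mu=\mathrm d\nu$, the right-hand sides add up to
\[
\int\phi^{r-1}\big[r(Y^p-1)+p(Y^p-Y)\big]\dd\nu .
\]
The bracket is non-negative where $Y\ge1$. Where $Y<1$, it is at least $-p(r+p)(1-Y)$, and
$\phi\le\rho_M(0)$. The Cauchy--Schwarz inequality and~\eqref{eq:rem} complete the proof.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fractional diffusion with absorption}\label{sec:abs}

In this section $\alpha=1$, $\bb=0$ and $\delta\ge0$. We first derive a differential inequality for
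\[
g(t)=G[\rho(t)|\rho_{M(t)}].
\]
We then solve it for $\delta>0$, show that the resulting exponent is optimal, and finally treat
$\delta=0$. Note that $g$ is lower semicontinuous, because $S$ is convex and $\rho$ is weakly
continuous. So a continuous upper bound for $g$ that holds for almost every $t$ holds for every $t$.

\subsection{Exponential convergence of weak solutions}

Add~\eqref{eq:dV} and~\eqref{eq:dS}, and subtract
$\frac{\mathrm d}{\mathrm dt}G[\rho_{M(t)}]=\frac12R^2M'$. Using~\eqref{eq:dM}, then~\eqref{eq:EED}
and Proposition~\ref{prop:force}, we obtain
\begin{align*}
g'&\le-J[\rho]-e^{-\lambda\delta t}\int\rho^r\Big(\Pi(\rho)+\frac{|x|^2-R^2}2\Big)\\
&\le-2g-(N-2s)Q[\rho]+Ce^{-\lambda\delta t}\rho_M(0)^{r-1}\big(S[\rho_M]Q[\rho]\big)^{1/2}.
\end{align*}
Young's inequality eliminates $Q$. Since $\rho_M(0)$ is a multiple of $M^{2\kappa/\lambda}$,
integration gives
\begin{equation}\label{eq:duhamel}
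g(t)\le e^{-2t}g(0)+C(N,s,r)\int_0^te^{-2(t-t')}e^{-2\lambda\delta t'}M(t')^\sigma\dd t',\qquad
\sigma=1+\frac2\lambda+\frac{4\kappa(r-1)}\lambda .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:abs}: upper bounds]
By~\eqref{eq:sup}, $\rho$ is uniformly bounded. So~\eqref{eq:dM} gives
$0\le-M'\le Ce^{-\lambda\delta t}M$, and hence $M_\infty>0$. Inserting $M(t')\le M(0)$
in~\eqref{eq:duhamel} yields $g\le C\omega^2$. The remaining bounds follow from
Theorem~\ref{thm:ineq} and Lemma~\ref{lem:dist}.
\end{proof}

\subsection{Optimality of the rate}

The lower bounds come from the moments. If $M$ stays in a compact subset of $(0,\infty)$, then for
each of the distances~\eqref{eq:dist},
\begin{equation}\label{eq:mom}
|\mm|+\big|V[\rho|\rho_M]\big|\le C\big(d(\rho,\rho_M)+G[\rho|\rho_M]\big).
\end{equation}
To see this, split $x_i$ and $|x|^2$ with a fixed smooth cut-off equal to $1$ on all the balls
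$B_{2R}$. For the compactly supported part $\varphi$, the integral $\int\varphi(\rho-\rho_M)$ is
bounded by a multiple of each distance. The other part is at most $C(|x|^2-R^2)_+$ in absolute value,
so Lemma~\ref{lem:dist} applies to it.

\begin{proof}[Proof of Theorem~\ref{thm:abs}: lower bounds]
We know that $g(t)=o(e^{-\min(1,\lambda\delta)t})$. By~\eqref{eq:mom}, it is enough to bound one of
the two moments from below.

Let $\lambda\delta\le1$, and put $v(t)=V[\rho(t)|\rho_{M(t)}]$. Since $H[\rho|\rho_M]\ge0$, we have
$E[\rho|\rho_M]\ge-v$. So~\eqref{eq:dV}, \eqref{eq:dM} and~\eqref{eq:profile} give
\[
v'\ge-\lambda v+e^{-\lambda\delta t}B(t),\qquad
B(t)=\int\rho^r\Big[\Big(1+\frac2\lambda\Big)\frac{V[\rho_M]}M-\frac{|x|^2}2\Big].
\]
By Lemma~\ref{lem:dist}, the uniformly bounded functions $\rho(t)$ converge to $\rho_{M_\infty}$ in
$L^1(\R^N,(1+|x|^2)\mathrm dx)$. So $B(t)$ converges to the same expression $B_\infty$ evaluated at
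$\rho_{M_\infty}$. As $\rho_M^{r-1}$ is radially decreasing, Chebyshev's integral inequality gives
$\int\frac12|x|^2\rho_M^r\le M^{-1}V[\rho_M]\int\rho_M^r$. Hence $B_\infty>0$. Since
$\lambda\delta\le1<\lambda$, we conclude that
\[
\liminf_{t\to\infty}e^{\lambda\delta t}v(t)\ge\frac{B_\infty}{\lambda-\lambda\delta}>0 .
\]

Let $\lambda\delta>1$. By~\eqref{eq:dm}, $(e^t\mm)'=O(e^{(1-\lambda\delta)t})$. So
$e^t\mm(t)=\int y\,u(y,\tau)\dd y$ has a limit. Translating the solution by $y_0$ adds $M_\infty y_0$
to this limit, which therefore vanishes for only one $y_0$.
\end{proof}

\subsection{The critical exponent}

\begin{proof}[Proof of Theorem~\ref{thm:crit}]
Now $\delta=0$ and $r-1=\lambda/N$. Thus $\sigma=1+2/\lambda+2\gamma$ and
$\int\rho_M^r=c_*M^{1+\gamma}$.

By~\eqref{eq:duhamel}, $g$ is bounded, and hence so is $V[\rho]$. If $M(t)$ had a positive limit, a
fixed ball would contain half of the mass at all times. Then $-M'=\int\rho^r$ would be bounded away
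from zero, which is impossible. So $M(t)\to0$.

By~\eqref{eq:sup}, it follows that $0\le-M'/M\le CM(t-1)^\gamma\to0$. Hence for every $\varepsilon>0$,
\[
M(t')\le C_\varepsilon e^{\varepsilon(t-t')}M(t),\qquad0\le t'\le t .
\]
Take $\varepsilon=1/\sigma$. Then~\eqref{eq:duhamel} gives $g(t)\le CM(t)^\sigma$, and~\eqref{eq:sup}
gives $\|\rho(t)\|_\infty^{r-1}\le CM(t)^\gamma$. By Lemma~\ref{lem:dist},
\begin{equation}\label{eq:critL1}
\|\rho-\rho_M\|_1\le CM^{1+\gamma},\qquad\text{and so}\qquad
M'=-\int\rho^r=-c_*M^{1+\gamma}+O(M^{1+2\gamma}).
\end{equation}
In other words, $(M^{-\gamma})'=\gamma c_*+O(M^\gamma)$. This gives first $M^\gamma=O(1/t)$, and then
$M^{-\gamma}=\gamma c_*t+O(\log t)$. The $L^1$ estimate follows from~\eqref{eq:critL1}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Fractional diffusion with convection}\label{sec:conv}

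Now $\alpha=0$, so the mass is conserved, and $g(t)=G[\rho(t)|\rho_M]$ is again lower semicontinuous.
Convection does not appear in~\eqref{eq:dS}, so it acts on $G$ only through the second moment.
By~\eqref{eq:dV}, \eqref{eq:dS} and~\eqref{eq:EED},
\begin{equation}\label{eq:gconv}
g'\le-2g+e^{-\lambda\theta t}\,\bb\cdot\!\int x\rho^q .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:free}]
For $\bb=0$, inequality~\eqref{eq:gconv} gives $g(t)\le e^{-2t}g(0)$. The other upper bounds follow
from Theorem~\ref{thm:ineq} and Lemma~\ref{lem:dist}. By~\eqref{eq:dm}, $\mm(t)=e^{-t}\mm(0)$.
So~\eqref{eq:mom} gives the lower bound unless the centre of mass of $u_0$ is the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conv}]
The function $\rho$ is uniformly bounded and $\int x\rho_M^q=0$. By the Cauchy--Schwarz inequality and
Lemma~\ref{lem:dist},
\[
\Big|\int x\rho^q\Big|\le C\int|x|\,|\rho-\rho_M|
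\le C\Big(2R\|\rho-\rho_M\|_1+\Big(M\int_{|x|>2R}|x|^2\rho\Big)^{1/2}\Big)\le Cg^{1/2}.
\]
Therefore~\eqref{eq:gconv} gives
\[
e^{2t}g(t)\le h(t):=1+g(0)+C\int_0^te^{(2-\lambda\theta)t'}g(t')^{1/2}\dd t' .
\]
Then $(h^{1/2})'\le Ce^{(1-\lambda\theta)t}$, and integration yields $g\le C\omega^2$. As before, the
other upper bounds follow from Theorem~\ref{thm:ineq} and Lemma~\ref{lem:dist}.

For the lower bound we integrate~\eqref{eq:dm}:
\[
e^t\mm(t)=\mm(0)+\bb\int_0^te^{(1-\lambda\theta)t'}\int\rho(x,t')^q\dd x\dd t',
\qquad\text{where}\quad\int\rho(t')^q\to\int\rho_M^q>0 .
\]
If $\lambda\theta\le1$, this gives $|\mm(t)|\ge c\,\omega(t)$ for large $t$. If $\lambda\theta>1$,
then $e^t\mm(t)$ has a limit. A translation by $y_0$ adds $My_0$ to it, so it is generically non-zero.
Since $g=o(\omega)$, the claim follows from~\eqref{eq:mom}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
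\section{Conclusion and open problems}\label{sec:end}

Replacing the Riesz energy by a local internal energy removes the restriction to one dimension from
the entropy method for Eq.~\eqref{eq:free}. The new relative entropy dominates the old one and also
controls the $L^1$ distance, so no interpolation with H\"older norms is needed. Solutions enter the
proofs only through Proposition~\ref{prop:basic}. The results therefore carry over to any other
translation invariant class of solutions with those properties.

Several questions are not settled here. The inequality
$2H[\rho|\rho_M]\le\int\rho|\nabla K*\rho+x|^2$ of~\cite{CHSV} is bypassed, and we do not prove it for
$N\ge2$. At the single absorption exponent with $\lambda\delta=1$, our upper and lower bounds differ
by the factor $(1+t)^{1/2}$. We expect this factor to be removable, unlike the factor $1+t$ in
Theorem~\ref{thm:conv}, which is necessary. Finally, we do not treat the regimes $\delta<0$ and
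$\theta\le0$, in which the limiting profiles are expected to be different from $\rho_M$.

\end{document}
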